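# A Kohno–Drinfeld theorem for the rational qKZ equations of an arbitrary simple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the rational qKZ equations with values in a tensor product of arbitrary finite-dimensional irreducible modules over the Yangian of a simple Lie algebra $\mathfrak g$. For every irrational step and every semisimple twist, we construct a fundamental solution in each asymptotic zone. We prove that the transition functions between these solutions are the trigonometric $R$-matrices of the quantum loop algebra. This extends the theorem of Mukhin and Varchenko for $\mathfrak{sl}_2$ and proves, for irreducible modules, the description of the monodromy conjectured by Frenkel and Reshetikhin.

## 1. Introduction

### 1.1. Known results

Frenkel and Reshetikhin [FR] conjectured that the monodromy of the qKZ equations of a Yangian is given by the $R$-matrix of the quantum loop algebra; see [GTL2, §1.3].

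- Tarasov and Varchenko [TV1] proved this for $\mathfrak{sl}_2$ and generic evaluation Verma modules.
- Mukhin and Varchenko [MV] treated irreducible evaluation modules of $\mathfrak{sl}_2$. They identified the solution space with a tensor product of $U_q\mathfrak{sl}_2$-modules, and computed the transition functions when the twist parameter is not real.
- For arbitrary $\mathfrak g$, Gautam and Toledano Laredo [GTL2] proved the *abelian* version, in which every $R$-matrix is replaced by the diagonal factor of its Gauss decomposition. They announced the non-abelian version, and reported an announcement by Okounkov covering simply-laced $\mathfrak g$.
- Gautam, Toledano Laredo and Wendlandt [GTLW, §9] related the full rational and trigonometric $R$-matrices by a meromorphic twist. They also disproved the conjecture of [GTL2] that this twist is holomorphic.
- For the multiplicative qKZ equations of Nakajima varieties, whose monodromy is elliptic, see Aganagic and Okounkov [AO].

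I know of no published proof of the non-abelian rational statement for general $\mathfrak g$. This paper gives one.

### 1.2. Notation

Let $\mathfrak g$ be a complex simple Lie algebra, with Cartan subalgebra $\mathfrak h$, simple roots $\alpha_i$ and positive root cone $Q_+$. Let $\rho\in\mathfrak h$ satisfy $\alpha_i(\rho)=1$ for all $i$. Short roots have squared length $2$, and root vectors satisfy $(x_\alpha^-,x_\alpha^+)=1$. Fix
$$\hbar\in\mathbb C\setminus\mathbb Q,\qquad q=e^{\pi\mathrm i\hbar}.$$

The Yangian $Y=Y_\hbar(\mathfrak g)$ has currents $\xi_i(u),x_i^\pm(u)$, with the conventions of [GTLW]. It is generated by $\mathfrak g$ and by commuting elements $T(h)$, linear in $h\in\mathfrak h$, where $T(\xi_{i,0})=\xi_{i,1}-\frac\hbar2\xi_{i,0}^2$. One has
$$\Delta T(h)=T(h)\otimes1+1\otimes T(h)-\hbar\sum_{\alpha>0}\alpha(h)\,x_\alpha^-\otimes x_\alpha^+.\tag{1}$$
On the shifted module $V(s)$, the element $T(h)$ acts as $T(h)+sh$.

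The quantum loop algebra $U=U_q(L\mathfrak g)$ has coproduct $\Delta E_i=E_i\otimes1+K_i\otimes E_i$, $\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i$. On the shifted module $\mathcal V(\zeta)$, the generators $E_0,F_0$ are multiplied by $\zeta,\zeta^{-1}$.

All modules are finite-dimensional. We suppress permutations of tensor factors. An operator is *normalized* if it fixes the product of the highest weight vectors.

Call an irreducible $Y$-module $L$ *integral* if the roots of its Drinfeld polynomials lie in $\frac\hbar2\mathbb Z$. Let $L^q$ be the irreducible $U$-module obtained by applying $x\mapsto e^{2\pi\mathrm ix}$ to these roots. By (F1) below, every irreducible $Y$-module has the form
$$V=L_1(c_1)\otimes\dots\otimes L_r(c_r),$$
with $L_j$ integral and the $c_j$ distinct modulo $\frac\hbar2\mathbb Z$. The factors may be taken in any order. Since $\hbar\notin\mathbb Q$, we can order them so that
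$$c_j-c_k\notin\tfrac\hbar2\mathbb Z-\mathbb Z_{>0}\qquad(j<k).\tag{2}$$
Put
$$V^q=L_1^q(e^{2\pi\mathrm ic_1})\otimes\dots\otimes L_r^q(e^{2\pi\mathrm ic_r}).$$
If no two Drinfeld roots of $V$ differ by an element of $\frac\hbar2\mathbb Z+(\mathbb Z\setminus0)$, then $V^q$ is the irreducible module with exponentiated roots, by Proposition 2(b) below. This includes all Kirillov–Reshetikhin modules.

### 1.3. The theorem

Let $V_1,\dots,V_n$ be irreducible $Y$-modules. Let
$$R_{ab}(s):V_a(s)\otimes V_b\to V_b\otimes V_a(s),\qquad \mathscr R_{ab}(\zeta):V_a^q(\zeta)\otimes V_b^q\to V_b^q\otimes V_a^q(\zeta)$$
be the normalized images of the universal $R$-matrices. They are rational functions, and $R_{ab}(\infty)=1$. For $\mu\in\mathfrak h$, the qKZ equations are
$$\begin{aligned}\Psi(s-e_a)={}&R_{a,a-1}(s_a-s_{a-1}-1)\cdots R_{a1}(s_a-s_1-1)\,e^{-\mu^{(a)}}\\&\times R_{an}(s_a-s_n)\cdots R_{a,a+1}(s_a-s_{a+1})\,\Psi(s),\qquad a=1,\dots,n.\end{aligned}\tag{3}$$
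For $\mathfrak{sl}_2$ these are the equations of [MV], with step $p=1/\hbar$ and variables $-ps_a$.

Define
$$\mathfrak A^\circ=\{\mu:\ 0<\operatorname{Im}\alpha(\mu)<2\pi\text{ for all }\alpha>0\}.$$
Let $\mathfrak A$ consist of those $\mu$ in the closure of $\mathfrak A^\circ$ such that $\operatorname{Re}\alpha(\mu)\ge0$ whenever $\alpha>0$ and $\operatorname{Im}\alpha(\mu)\in\{0,2\pi\}$.

Every semisimple element of the simply connected group is conjugate to $e^{-\mu}$ with $\mu\in\mathfrak A$. Indeed, move $\operatorname{Im}\mu/2\pi$ into the closed alcove by the affine Weyl group, and then adjust $\operatorname{Re}\mu$ by the stabilizer. The $R_{ab}$ are $\mathfrak g$-invariant, so the assumption $\mu\in\mathfrak A$ loses no generality.

For an ordering $\sigma$ of $\{1,\dots,n\}$, written $\prec$, put
$$Z_\sigma=\{s:\operatorname{Re}(s_a-s_b)\ge C\text{ for }a\prec b\},\qquad \Lambda_\sigma(s)=e^{s\cdot\mu}\prod_{a\prec b}(s_a-s_b)^{-\hbar\Omega_{ab}}.$$
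Here $s\cdot\mu=\sum_as_a\mu^{(a)}$. The operator $\Omega_{ab}$ is the canonical element of $\mathfrak h\otimes\mathfrak h$ acting on $V_a\otimes V_b$, minus its value on the highest weight vector.

**Theorem.** *Let $\hbar\notin\mathbb Q$ and $\mu\in\mathfrak A$. There are $C>0$ and, for each ordering $\sigma$, a meromorphic fundamental solution*
$$\Psi_\sigma(s):V_1^q\otimes\dots\otimes V_n^q\longrightarrow V_1\otimes\dots\otimes V_n$$
*of (3), with the following properties.*

**(A) Transition functions.** *If $\tau$ is obtained from $\sigma$ by exchanging two neighbours $a\prec b$, then*
$$\Psi_\tau(s)^{-1}\Psi_\sigma(s)=\mathscr R_{ab}\big(e^{2\pi\mathrm i(s_a-s_b)}\big).$$

**(B) Growth.** *On $Z_\sigma$, the function $\Psi_\sigma(s)e^{-s\cdot\mu}$ and its inverse are holomorphic and of polynomial growth.*

**(C) Asymptotics.** *For $\mu\in\mathfrak A^\circ$, the solutions depend holomorphically on $\mu$. There are weight-preserving linear isomorphisms $\Upsilon_a(\mu):V_a^q\to V_a$, independent of $\sigma$, such that*
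$$\Psi_\sigma(s)=\big(\Upsilon_1\otimes\dots\otimes\Upsilon_n+o(1)\big)\Lambda_\sigma(s)$$
*as $\operatorname{Re}(s_a-s_b)\to+\infty$ for all $a\prec b$, uniformly in $\operatorname{Im}s$.*

**(D) Uniqueness.** *For $\mu=0$, property (B) determines $\Psi_\sigma$ up to a constant right factor. For $\mu\in\mathfrak A^\circ$ outside finitely many real hyperplanes, (B) and (C) determine $\Psi_\sigma$.*

In particular, the space of meromorphic solutions is identified with $V_1^q\otimes\dots\otimes V_n^q$ tensored with the field of periodic meromorphic functions.

The theorem concerns the full non-abelian equations. It covers every simple $\mathfrak g$, including the non-simply-laced ones, every finite-dimensional irreducible module, and every semisimple twist, including $\mu=0$. The case $|q|=1$ is allowed. Rational $\hbar$ and infinite-dimensional modules, which [MV] partly covers for $\mathfrak{sl}_2$, are not treated.

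**Method.** We use no integral formulas. We solve a differential equation in $\mu$, namely one component of the dynamical, or trigonometric Casimir, connection [TV2, TL]. We multiply its solution by the twist of [GTL2, GTLW] and prove that the poles of the two factors cancel in the zone. The idea of removing such poles by a periodic triangular matrix is analogous to the pole subtraction of [AO].

## 2. Results used

"Generic" means outside a set of measure zero. "Regular" means holomorphic with holomorphic inverse.

**(F1) Poles** [GTL1, §3; GW]. On a $Y$-module $M$, the currents $\xi_i(u)^{\pm1}$ and $x_i^\pm(u)$ are rational. Let $\operatorname{Pol}M$ be their set of poles. If $L$ is integral, then $\operatorname{Pol}L\subset\frac\hbar2\mathbb Z$. Expanding the eigenvalues of $\log\xi_i(u)$ at infinity then shows that the eigenvalues of $T(\rho)$ on $L$ lie in $\hbar\mathbb Q$. If the $L_j$ are integral and the $z_j$ are distinct modulo $\frac\hbar2\mathbb Z$, then $\bigotimes L_j(z_j)$ is irreducible. Hence the normalized $R$-matrix of two integral modules is regular outside $\frac\hbar2\mathbb Z$. Tensor products of irreducible $U$-modules are likewise irreducible for generic shifts.

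**(F2) The functor $\mathbf\Gamma$** [GTL1]. Call $M$ *non-congruent* if no two points of $\operatorname{Pol}M$ differ by a nonzero integer. The weight-graded space $M$ then carries a $U$-module structure $\mathbf\Gamma(M)$, and morphisms of $Y$-modules are $U$-linear. One has $\mathbf\Gamma(M(s))=\mathbf\Gamma(M)(e^{2\pi\mathrm is})$. The functor preserves irreducibility and exponentiates Drinfeld roots, so we take $L^q=\mathbf\Gamma(L)$. For $i\ne0$, the generator $E_i$ acts as a constant multiple of
$$\oint g_i(u)x_i^+(u)\,du,\qquad g_i(u)=\lim_{m\to\infty}m^{-\hbar\xi_{i,0}}\xi_i(u+1)\cdots\xi_i(u+m).\tag{4}$$
The contour surrounds $\operatorname{Pol}M$ and none of its nonzero integer translates.

**(F3) Drinfeld tensor products** [GTL2, §4]. For both $Y$ and $U$ there is a functorial, associative product $\otimes_D$. It is defined for modules with disjoint sets of poles and is rational in the shifts. For $Y$, the current $\xi_i(u)$ acts on $M\otimes_DM'$ as $\xi_i(u)\otimes\xi_i(u)$, so $T(h)$ acts as $T(h)\otimes1+1\otimes T(h)$. The current $x_i^+(u)$ acts as
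$$x_i^+(u)\otimes1+\frac1{2\pi\mathrm i}\oint\frac{\xi_i(v)\otimes x_i^+(v)}{u-v}\,dv,\tag{5}$$
where the contour surrounds $\operatorname{Pol}M'$ but neither $u$ nor $\operatorname{Pol}M$. There is a symmetric formula for $x_i^-(u)$.

**(F4) Unitriangular twists.** For all but finitely many $s$ there is an isomorphism $R^-:M(s)\otimes M'\to M(s)\otimes_DM'$, rational in $s$ [GTLW, Theorem 4.1]. It equals $1$ plus terms that lower the weight of $M$ by nonzero elements of $Q_+$. The same statement holds for $U$ [KT; EKP; GTLW, §9]; see also [Z] for its rationality.

**(F5) The abelian twist** [GTL2, §§5, 7]. For irreducible $Y$-modules $L,L'$, the normalized intertwiner $R^0(s):L(s)\otimes_DL'\to L'\otimes_DL(s)$ lies in the commutative algebra generated by the $\xi$-currents of the two factors. It equals $1+\hbar\Omega/s+O(s^{-2})$. Put
$$J^0(s)=\lim_{m\to\infty}m^{-\hbar\Omega}R^0(s+1)\cdots R^0(s+m).$$
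For integral $L_j$ and generic $z$, the operator $\prod_{j<k}J^0_{jk}(z_j-z_k)$ is an isomorphism
$$\mathbf\Gamma(L_1(z_1))\otimes_D\dots\otimes_D\mathbf\Gamma(L_\ell(z_\ell))\to\mathbf\Gamma\big(L_1(z_1)\otimes_D\dots\otimes_DL_\ell(z_\ell)\big).$$
This is the tensor structure of [GTL2], iterated using the cabling identities and divided by its value on the highest weight vector. The product formula gives
$$J^0(s-1)=R^0(s)J^0(s),\qquad J^0(s)s^{\hbar\Omega}\to1\quad(|s|\to\infty,\ \operatorname{Re}s\text{ bounded below}).\tag{6}$$

**(F6) Expansions of trigonometric $R$-matrices** [FR; Da]. Let $\mathscr R_\beta(w)$ be the part of the normalized $R$-matrix of two irreducible $U$-modules that changes the weights by $(\beta,-\beta)$. The power $w^k$ occurs in its expansion at $0$ only if $k\delta+\beta$ is a nonnegative combination of simple affine roots. This follows from the form of the universal $R$-matrix. By unitarity, $w^k$ occurs at $\infty$ only if $-(k\delta+\beta)$ is such a combination.

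Let $\eta$ lie in the closed fundamental alcove, and let $\vartheta\ge0$ be the least value of a simple affine root at $\eta$. It follows that, for $w$ outside fixed neighbourhoods of the poles,
$$\mathscr R_0(w)=O(1),\qquad |w|^{\beta(\eta)}\mathscr R_\beta(w)=O\big(\min(|w|,|w|^{-1})^{\vartheta}\big)\quad(\beta\ne0).\tag{7}$$

## 3. The twist is regular at non-congruent points

The weight argument in the next lemma is similar to one in [GW, §3].

**Lemma 1.** *Let $M$ be a $\mathfrak g$-module or a type 1 $U_q\mathfrak g$-module, with raising operators $E_i$, and let $M'$ be a finite-dimensional vector space. Grade $\operatorname{End}(M\otimes M')$ by $\operatorname{ad}(\rho\otimes1)$. Let $X=X_0+X_{-1}+\cdots$ be a meromorphic germ, in any number of variables, with $X_0$ regular. Suppose that $Xe_i=e_i'X$ for holomorphic germs $e_i,e_i'$ such that $e_i-E_i\otimes1$ has only degrees $\le0$. Then $X$ is regular.*

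*Proof.* Replace $X$ by $X_0^{-1}X$ and $e_i'$ by $X_0^{-1}e_i'X_0$. Then $X_0=1$, and $e_i'-E_i\otimes1$ also has only degrees $\le0$. The degree $1-d$ part of $Xe_i=e_i'X$ expresses $[E_i\otimes1,X_{-d}]$ through $X_0,\dots,X_{-d+1}$ and holomorphic germs. By induction on $d$, it suffices to show that the constant linear map $y\mapsto([E_i,y])_i$ is injective on endomorphisms of $M$ of any weight $\beta$ with $\beta(\rho)<0$.

Suppose that such a $y$ commutes with every $E_i$. Choose $i$ with $\beta(\alpha_i^\vee)<0$. Let $v$ be a lowest weight vector for the $i$-th rank one subalgebra, of weight $-k$. Then $yv$ has weight at most $-k-1$ and is killed by $E_i^{k+1}$, so $yv=0$. The vectors $E_i^mv$ span $M$, so $y=0$. ∎

Fix integral modules $L_1,\dots,L_\ell$. Let $z\in\mathbb C^\ell$ and $\zeta_j=e^{2\pi\mathrm iz_j}$. We work in the algebra of endomorphisms of $\bigotimes L_j$ that preserve the total weight. The *components* of an operator are its parts that change the weights of the factors by given amounts. For a set $B$ of indices, write $h^B=\sum_{j\in B}h^{(j)}$ and $e_B=\sum_{j\in B}e_j$. The *$B$-degree* is the eigenvalue of $\operatorname{ad}\rho^B$.

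For an ordering $\sigma$ of $\{1,\dots,\ell\}$, let $M_\sigma(z)$ and $D_\sigma(z)$ be the standard and Drinfeld products of the $L_j(z_j)$ in that order. Let $\mathcal M_\sigma$ and $\mathcal D_\sigma$ be the corresponding products of the $L_j^q(\zeta_j)$. For generic $z$ there are unique normalized isomorphisms
$$N_\sigma:M_\sigma\to D_\sigma,\qquad\mathcal N_\sigma:\mathcal M_\sigma\to\mathcal D_\sigma,$$
$$R_{\tau\sigma}:M_\sigma\to M_\tau,\qquad R^0_{\tau\sigma}:D_\sigma\to D_\tau,\qquad\mathscr R_{\tau\sigma}:\mathcal M_\sigma\to\mathcal M_\tau.$$
They are the unique solutions of linear systems with rational coefficients, so they are rational in $z$ or in $\zeta$. The last three are ordered products of two-factor $R$-matrices.

Write $\sigma=(B,B')$ if $B$ is an initial segment of $\sigma$ with complement $B'$. A subscript $B$ refers to the factors in $B$, in their induced order. By uniqueness, $N_\sigma=(N_B\otimes N_{B'})R^-_{B,B'}$, where $R^-_{B,B'}$ is the twist (F4) for $M_B\otimes M_{B'}$. Thus:

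**(T)** *$N_\sigma$ equals $N_B\otimes N_{B'}$ plus terms that lower the weight of $B$ by nonzero elements of $Q_+$. The same holds for $\mathcal N_\sigma$.*

In particular, both are unipotent. Define
$$J^0_\sigma=\prod_{j\prec k}J^0_{jk}(z_j-z_k),\qquad J_\sigma=N_\sigma^{-1}J_\sigma^0\,\mathcal N_\sigma.$$
For generic $z$, $J_\sigma$ is a normalized isomorphism $\mathcal M_\sigma\to\mathbf\Gamma(M_\sigma)$. Uniqueness of normalized isomorphisms gives
$$N_\tau R_{\tau\sigma}=R^0_{\tau\sigma}N_\sigma,\qquad R_{\tau\sigma}J_\sigma=J_\tau\mathscr R_{\tau\sigma}.\tag{8}$$

Choose a finite set $\Sigma=-\Sigma\subset\frac\hbar2\mathbb Z$ that contains all the sets $\operatorname{Pol}L_j-\operatorname{Pol}L_k$ and all poles of the $R_{jk}^{\pm1}$.

**Proposition 2.**

(a) *$N_\sigma$ and $R^0_{\tau\sigma}$ are regular off the hyperplanes $z_j-z_k\in\Sigma$.*

(b) *$J_\sigma$ is regular off the hyperplanes $z_j-z_k\in\Sigma+(\mathbb Z\setminus0)$.*

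(c) *$\mathcal N_\sigma$ and $\mathscr R_{\tau\sigma}$ are regular off the hyperplanes $z_j-z_k\in\Sigma+\mathbb Z$.*

*Proof.* For generic $z$ we have $M_\sigma\cong D_\sigma$. By (F3), the currents on $M_\sigma(z)$ then become polynomial in $u$ after multiplication by a fixed power of $\prod_j\prod_{c\in\operatorname{Pol}L_j}(u-z_j-c)$. Their Laurent coefficients at $u=\infty$ are polynomial in $z$, so this holds for all $z$.

It follows from (5) that the action of $x_{i,0}^+$ on $M_B\otimes_DM_{B'}$ is holomorphic wherever
$$z_j-z_k\notin\Sigma\quad\text{for all }j\in B,\ k\in B'.\tag{9}$$
By Lemma 1, $R^-_{B,B'}$ is regular on the set (9). Part (a) follows by induction on $\ell$ and from (8).

On the open set in (b), the module $M_\sigma(z)$ is non-congruent. Locally in $z$ we can use a fixed contour in (4), so the action of $E_i$ on $\mathbf\Gamma(M_\sigma(z))$ is holomorphic there.

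Relabel so that $\sigma=(1,B')$, and let $\tau=(B',1)$. By Lemma 1, it suffices to prove that the part of $J_\sigma$ of $\{1\}$-degree zero is regular. This part is $\mathsf QJ_{B'}$, where
$$\mathsf Q=N_{B'}^{-1}\Big(\prod_{k\ne1}J^0_{1k}\Big)N_{B'}=\lim_{m\to\infty}m^{-\hbar\sum_k\Omega_{1k}}\,\mathsf Q_1\cdots\mathsf Q_m,$$
$$\mathsf Q_m=N_{B'}^{-1}R^0_{\tau\sigma}(z+me_1)N_{B'}=\big(R^-_{B',1}\,R_{\tau\sigma}\,(R^-_{1,B'})^{-1}\big)(z+me_1).$$
The factor $J_{B'}$ is regular by induction on $\ell$. For $m\ge1$, the point $z+me_1$ satisfies (9) with $B=\{1\}$, so $\mathsf Q_m$ is regular. The partial products and their inverses converge locally uniformly off the hyperplanes in (a). By the maximum principle they also converge across those hyperplanes. So $\mathsf Q$ is regular, which proves (b).

Part (c) follows from $\mathcal N_\sigma=(J_\sigma^0)^{-1}N_\sigma J_\sigma$ and (8). ∎

## 4. Construction of solutions

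Put
$$A(\mu)=T(\rho)-\hbar\sum_{\alpha>0}\frac{\alpha(\rho)}{e^{\alpha(\mu)}-1}\,x_\alpha^-x_\alpha^+,$$
and let $A_\sigma(z;\mu)$ be its action on $M_\sigma(z)$. Then $A_\sigma(z;\mu)=\sum_jz_j\rho^{(j)}+A_\sigma(0;\mu)$. Consider the ordinary differential equation, along the lines $\mu+t\rho$,
$$\partial_\rho F=A_\sigma(z;\mu)F.\tag{10}$$

With $f_\alpha=(e^{\alpha(\mu)}-1)^{-1}$, formula (1) gives
$$\Delta A=A\otimes1+1\otimes A-\hbar\sum_{\alpha>0}\alpha(\rho)\big[(1+f_\alpha)\,x_\alpha^-\otimes x_\alpha^++f_\alpha\,x_\alpha^+\otimes x_\alpha^-\big].$$
Since $1+f_\alpha=e^{\alpha(\mu)}f_\alpha$, we get $\Delta A=\operatorname{Ad}(e^{-\mu}\otimes1)\Delta^{\rm op}A$. So for $\sigma=(B,B')$, $\tau=(B',B)$ and $\kappa=e^{-\mu^B}$,
$$A_\sigma(z-e_B;\mu)=\kappa A_\tau(z;\mu)\kappa^{-1}-\rho^B.\tag{11}$$
Thus multiplication by $\kappa$ takes solutions of (10) for $(\tau,z)$ to solutions for $(\sigma,z-e_B)$.

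Let $\Theta(z;h)=\sum_j(T(h)^{(j)}+z_jh^{(j)})$ be the action of $T(h)$ on any $D_\sigma(z)$, and write $\Theta=\Theta(z;\rho)$. By the triangularity in (1), $T(\rho)$ has the same eigenvalues as $\Theta$ on each weight space of $M_\sigma(z)$.

For $m\in\mathbb Z\setminus0$, the operator $m+\operatorname{ad}\Theta$ is invertible except on hyperplanes
$$m+\sum_jn_jz_j+\hbar r=0.$$
Here $(n,r)$ ranges over a finite subset of $\mathbb Z^\ell\times\mathbb Q$ with $\sum n_j=0$. We have $n\ne0$ because $\hbar\notin\mathbb Q$. Call these the *resonance hyperplanes*. Let $\mathcal H$ be the locally finite family consisting of them and of the hyperplanes $z_j-z_k\in\Sigma+\mathbb Z$.

Expand $A=T(\rho)+\sum_{\nu\ge1}A_\nu$, with $A_\nu$ homogeneous of degree $\nu$ in the variables $e^{-\alpha_i(\mu)}$. On $M_\sigma(z)$ define $H_\sigma=\sum_{m\ge0}H_m$ by
$$H_0=1,\qquad(m+\operatorname{ad}T(\rho))H_m=-\sum_{\nu=1}^mA_\nu H_{m-\nu}.\tag{12}$$
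Off the resonance hyperplanes, the inverses of $m+\operatorname{ad}T(\rho)$ are bounded uniformly in $m$ and locally uniformly in $z$. So the series converges geometrically, to a matrix close to $1$, when all $\operatorname{Re}\alpha_i(\mu)$ are large.

The function $F_\sigma=H_\sigma e^{T(\mu)}$ solves (10). By (10), it extends holomorphically to
$$\mathcal O=\{\mu:\ e^{\alpha(\mu+t\rho)}\ne1\text{ for all }\alpha>0,\ t\ge0\}\supset\mathfrak A^\circ.$$
It is regular in $z$ off the resonance hyperplanes. It is meromorphic in $z$, since locally only finitely many of the operators in (12) fail to be invertible. By (12) it commutes with intertwiners, so $R_{\tau\sigma}F_\sigma=F_\tau R_{\tau\sigma}$.

Put $G_\sigma=N_\sigma H_\sigma N_\sigma^{-1}$ and $W_\sigma=N_\sigma^{-1}G_\sigma$. Our solutions are
$$X_\sigma(z;\mu)=F_\sigma J_\sigma=W_\sigma\,e^{\Theta(z;\mu)}J_\sigma^0\,\mathcal N_\sigma.\tag{13}$$

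**Proposition 3.** *For all orderings $\sigma,\tau$,*
$$R_{\tau\sigma}X_\sigma=X_\tau\mathscr R_{\tau\sigma}.\tag{14}$$
*For $\sigma=(B,B')$ and $\tau=(B',B)$,*
$$X_\sigma(z-e_B)=e^{-\mu^B}R_{\tau\sigma}(z)X_\sigma(z).\tag{15}$$

*Proof.* Equation (14) follows from (8). For (15), we first show that
$$W_\sigma(z-e_B)=\kappa W_\tau(z)\kappa^{-1}.\tag{16}$$
We have $e^{\Theta(z-e_B;\mu)}=\kappa e^{\Theta(z;\mu)}$. By (11), both sides of (16), multiplied on the right by this matrix, solve the same equation (10). Hence
$$S=W_\sigma(z-e_B)^{-1}\kappa W_\tau(z)\kappa^{-1}$$
satisfies $\partial_\rho S=[\Theta(z-e_B;\rho),S]$.

Along $\mu+t\rho$, the function $S$ is a Laurent series $\sum S_mx^m$ in $x=e^{-t}$. Therefore $(m+\operatorname{ad}\Theta(z-e_B;\rho))S_m=0$. For generic $z$, this forces $S=S_0$ and forces $S_0$ to have $B$-degree zero.

Now take the coefficient of $x^0$ in $B$-degree zero in the identity $W_\sigma(z-e_B)S=\kappa W_\tau(z)\kappa^{-1}$. By (T), and because $N_B$ depends only on differences of its variables, we obtain
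$$(N_B\otimes N_{B'})^{-1}S=(N_B\otimes N_{B'})^{-1}.$$
So $S=1$, which proves (16).

By (6), $J^0_\sigma(z-e_B)=R^0_{\tau\sigma}(z)J^0_\sigma(z)$. Also $\mathcal N_\sigma$ is periodic, $R^0_{\tau\sigma}$ commutes with $\Theta(z;\mu)$, and $W_\tau R^0_{\tau\sigma}=R_{\tau\sigma}W_\sigma$ by (8). Substituting these facts and (16) in (13) gives (15). ∎

**Proposition 4.** *$X_\sigma$ is regular off the hyperplanes $z_j-z_k\in\Sigma-\mathbb Z_{>0}$ with $j\prec k$.*

*Proof.* The function $X_\sigma$ is regular off $\mathcal H$, and singularities in codimension two are removable. So it suffices to consider a generic point of each hyperplane $P\in\mathcal H$ not listed in the statement.

*Case 1: $P$ is $z_j-z_k=c$, with $c\in\Sigma$.* Since $\hbar\notin\mathbb Q$, this is neither a resonance hyperplane nor one of the hyperplanes of Proposition 2(b). So both $F_\sigma$ and $J_\sigma$ are regular.

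*Case 2: $P$ is $z_j-z_k=c+m$, with $j\prec k$, $c\in\Sigma$ and $m\ge1$.* Apply (15) with $j\in B$ and $k\in B'$. The matrix $R_{\tau\sigma}$ is regular at a generic point of $P$, so the claim reduces from $m$ to $m-1$, and hence to Case 1.

*Case 3: $P$ is not of the form $z_j-z_k\in\Sigma+\mathbb Z$.* Choose an initial segment $B$ with $e_B$ not parallel to $P$, and let $\tau=(B',B)$. The translates $P+\mathbb Ze_B$ are distinct. The matrices $N_\sigma$, $N_\tau$, $R^0_{\tau\sigma}$ and $J_\sigma$ are regular at their generic points.

Along $\mu+t\rho$, write $G_\sigma=\sum G_{\sigma,m}x^m$. Each $G_{\sigma,m}$ is rational in $z$, and
$$G_{\tau,m}=R^0_{\tau\sigma}G_{\sigma,m}(R^0_{\tau\sigma})^{-1},\qquad(N_\sigma^{-1}G_\sigma)(z-e_B)=\kappa\,(N_\tau^{-1}G_\tau)(z)\,\kappa^{-1}.\tag{17}$$
Here $N_\sigma$ has $B$-degrees $\le0$, $N_\tau$ has $B$-degrees $\ge0$, and $R^0_{\tau\sigma}$ has $B$-degree zero. Conjugation by $\kappa$ multiplies a component of $B$-degree $d$ by a nonzero constant times $x^d$.

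Suppose that some $G_{\sigma,m}$ has a pole along one of the translates, and take $m$ minimal. We use the second identity in (17), along all the translates.

- For $d>0$, compare the coefficients of $x^m$ in degree $d$. The right side involves only $G_{\tau,m-d}$. So the positive-degree part of $N_\sigma^{-1}G_{\sigma,m}$ has no poles. Multiplying by $N_\sigma$, the same is true of $G_{\sigma,m}$.
- For $d<0$, compare the coefficients of $x^{m+d}$ in degree $d$. In the same way, the negative-degree part of $G_{\tau,m}$ has no poles.

By the first identity in (17), only the degree-zero parts of $G_{\sigma,m}$ and $G_{\tau,m}$ can have poles. Comparing the coefficients of $x^m$ in degree zero now shows that $G_{\sigma,m}$ has a pole along a translate $P'$ if and only if it has one along $P'-e_B$. It therefore has infinitely many polar hyperplanes, which contradicts rationality.

So every $G_{\sigma,m}$ is holomorphic at a generic point of $P$. By the maximum principle on small transversal discs, the geometric bounds on these coefficients extend across $P$. Hence $G_\sigma$ is regular there for large $t$. By (10), $F_\sigma$ is regular there for all $\mu\in\mathcal O$. ∎

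**Example.** Take $\mathfrak g=\mathfrak{sl}_2$ and $L_1=L_2=\mathbb C^2$. Put $u=z_1-z_2$ and $w=e^{2\pi\mathrm iu}$. In the basis $v_+\otimes v_-,\ v_-\otimes v_+$,
$$N=\begin{pmatrix}1&0\\ \frac\hbar u&1\end{pmatrix},\qquad J^0=\begin{pmatrix}\frac{\Gamma(u+1)}{\Gamma(u+1-\hbar)}&0\\0&\frac{\Gamma(u+1+\hbar)}{\Gamma(u+1)}\end{pmatrix},\qquad\mathcal N=\begin{pmatrix}1&0\\ \frac{(q-q^{-1})w}{w-1}&1\end{pmatrix}.$$
In $J=N^{-1}J^0\mathcal N$ the poles at $u=0$ cancel, by Euler's reflection formula. The poles at $u=1,2,\dots$ remain in $J$ and cancel in $X=FJ$.

## 5. Estimates

Write each $V_a$ as in §1.2, and list all the integral factors as $L_1,\dots,L_\ell$. They form blocks $B_1,\dots,B_n$. Put
$$z_j=s_a+c_j\qquad(j\in B_a).$$
An ordering of the blocks induces an ordering of the factors. After relabelling, it suffices to treat the standard ordering, and we drop the subscript $\sigma$. Superscripts $(a)$ refer to blocks.

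Put $u_a=s_a-s_{a+1}$, so that $Z=\{\operatorname{Re}u_a\ge C\}$. Let $c$ vary in a small closed polydisc around its given value. By (2) and Proposition 4, $X$ is regular for all such $c$ and all $s\in Z$, once $C$ is large.

A superscript $\flat$ denotes the tensor product of the corresponding objects for the individual blocks, evaluated at $c$. For example, $X^\flat=\bigotimes_aX_{B_a}(c;\mu)$. These operators preserve the weight of each block. Define
$$\Xi=Xe^{-s\cdot\mu},\qquad\Phi=X\Lambda^{-1}.$$
Both depend on $s$ only through $u$, so we may take $s_n=0$. In this section $o(1)$ refers to $\min_a\operatorname{Re}u_a\to\infty$, uniformly in $\operatorname{Im}s$.

### 5.1. Large real part of the twist

**Proposition 5.** *There are constants $C,p_0,t_0$ such that the following holds, locally uniformly in $\mu$, whenever $\operatorname{Re}\alpha_i(\mu)\ge t_0$ for all $i$.*

(a) *If $\mu\in\mathfrak A$, then $\Xi^{\pm1}=O(\prod_a|u_a|^{p_0})$ on $Z$.*

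(b) *If $\mu\in\mathfrak A^\circ$, then $\Phi$ is bounded on $Z$, and $\Phi=X^\flat+o(1)$.*

*Proof.* **Step 0: avoiding the poles of the factors.** The family $\mathcal H$ is contained in finitely many families of equally spaced parallel hyperplanes. Choose a short vector $v\in\mathbb C^\ell$ parallel to none of them. For every $z$, the disc $\{z+\lambda v:|\lambda|\le2\}$ meets a bounded number of these hyperplanes. So there is $\varepsilon>0$, independent of $z$, such that some circle $|\lambda|=r_0\in[\frac12,1]$ stays at distance at least $\varepsilon$ from $\mathcal H$.

Regard $\lambda v$ as a change of $c$. The functions $\Xi^{\pm1}$, $\Phi$ and $X^\flat$ are holomorphic in $c$. By the maximum principle, it suffices to prove the estimates uniformly at points $z$ at distance at least $\varepsilon$ from $\mathcal H$. We consider only such points. At them, $N^\flat$, $\mathcal N^\flat$, $J^{0\flat}$ and their inverses are bounded.

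**Step 1: the factor $N$.** By (1), $T(\rho)$ acts on $M(z)$ as $\Theta+\mathsf b$, with $\mathsf b$ independent of $z$. Hence $[\Theta,N]=N\mathsf b$.

By (T), a component of $N-N^\flat$ lowers the weights of the sets $B_1\cup\dots\cup B_a$ by elements $\gamma_a\in Q_+$, not all zero. On such components,
$$\operatorname{ad}\Theta=-\sum_a\gamma_a(\rho)u_a+O(1).$$
Therefore $\|N-N^\flat\|\le\mathrm{const}\cdot\|N\|/\min_a\operatorname{Re}u_a$. For large $C$, it follows that $N$ is bounded and that $N=N^\flat+o(1)$. Since $N$ is unipotent, the same holds for the inverses.

**Step 2: the factor $G$.** Put $\tilde A_\nu=NA_\nu N^{-1}$. Conjugating (12) by $N$ gives
$$(m+\operatorname{ad}\Theta)G_m=-\sum_\nu\tilde A_\nu G_{m-\nu}.$$
The $G_m^\flat$ satisfy the same recursion, with $\tilde A_\nu^\flat=N^\flat\big(\sum_aA_\nu^{(a)}\big)(N^\flat)^{-1}$ in place of $\tilde A_\nu$.

On each space of components, $m+\operatorname{ad}\Theta$ is a scalar plus a fixed operator. Since $z$ stays away from the resonance hyperplanes, its inverse is bounded uniformly in $m\ge1$ and in $z$. Thus
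$$\|G_m\|,\ \|G_m^\flat\|\le(\mathrm{const}\cdot e^{-t_0})^m.$$
Fix $t_0\ge1$ so that these bounds are at most $3^{-m}$. Then $G^{\pm1}$ is bounded.

Subtracting the two recursions gives
$$(m+\operatorname{ad}\Theta)(G_m-G_m^\flat)=-\sum_\nu\tilde A_\nu(G_{m-\nu}-G^\flat_{m-\nu})-\sum_\nu(\tilde A_\nu-\tilde A_\nu^\flat)G^\flat_{m-\nu}.$$
The difference $A_\nu-\sum_aA_\nu^{(a)}$ is a combination of the operators $(x_\alpha^+)^{(a)}(x_\alpha^-)^{(b)}$ with $a\ne b$. So by Step 1, up to $o(1)$, the last sum consists of bounded terms on which $\operatorname{ad}\Theta=\alpha(\rho)(s_a-s_b)+O(1)$. On these terms $(m+\operatorname{ad}\Theta)^{-1}=o(1)$ for fixed $m$. Induction on $m$ gives $G_m=G_m^\flat+o(1)$. By the geometric bound, $G=G^\flat+o(1)$.

**Step 3: the factor $\mathcal N$.** Put $\eta=\operatorname{Im}\mu/2\pi$. Factor $\Lambda=\Lambda_1\Lambda_0\Pi$, where
$$\Lambda_1=e^{s\cdot\operatorname{Re}\mu},\qquad\Lambda_0=e^{2\pi\mathrm i\,s\cdot\eta},\qquad\Pi=\prod_{a<b}(s_a-s_b)^{-\hbar\Omega_{ab}}.$$

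Let $I$ be a union of consecutive blocks, and let $\bar I$ be the same set of factors in reversed order. By (8),
$$\mathscr R_{\bar II}=\mathcal N_{\bar I}^{-1}\,\mathscr R^0\,\mathcal N_I,\qquad\mathscr R^0=\prod_{j<k\text{ in }I}J^0_{kj}(z_k-z_j)^{-1}R^0_{jk}(z_j-z_k)J^0_{jk}(z_j-z_k).\tag{18}$$
By (6), each factor of $\mathscr R^0$ is periodic, and it and its inverse stay bounded as $\operatorname{Im}(z_j-z_k)\to\pm\infty$. So $(\mathscr R^0)^{\pm1}$ is bounded at our points.

By (T), formula (18) is a block Gauss decomposition. Gaussian elimination expresses the entries of $\mathcal N_I$ as fixed polynomials in the entries of $\mathscr R_{\bar II}$ and $(\mathscr R^0)^{-1}$. The same polynomials apply after conjugation by $\Lambda_0$ or by $\Lambda_0\Pi$, since these conjugations preserve triangularity and fix $\mathscr R^0$.

The matrix $\mathscr R_{\bar II}$ is a product of matrices $\mathscr R_{jk}(\zeta_j/\zeta_k)$. By (7), each $\operatorname{Ad}(\Lambda_0)\mathscr R_{jk}$ is bounded. Hence $\operatorname{Ad}(\Lambda_0)\mathcal N$ is bounded. With $\gamma_a$ as in Step 1, conjugation by $\Lambda_1$ multiplies a component of $\mathcal N$ by a number of modulus
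$$\exp\Big(-\sum_a\gamma_a(\operatorname{Re}\mu)\operatorname{Re}u_a\Big)\le1.\tag{19}$$
So for $\mu\in\mathfrak A$, the unipotent matrix $\operatorname{Ad}(e^{s\cdot\mu})\mathcal N$ and its inverse are bounded.

Now let $\mu\in\mathfrak A^\circ$, so that $\vartheta>0$ in (7). Let $j\in B_a$ and $k\in B_b$, with $a<b$. Conjugation by $\Pi$ multiplies a matrix entry of $\mathscr R_{jk}$ by a number whose modulus is comparable to a product of fixed powers of $|s_a-s_b|$ and of the ratios $|s_a-s_e|/|s_b-s_e|$, $e\ne a,b$. All differences have modulus at least $1$ on $Z$. So, by the triangle inequality, this number is $O(|s_a-s_b|^{p_1})$ for some $p_1$. The component $\beta=0$ is unchanged. By (7), the other components of $\operatorname{Ad}(\Lambda_0)\mathscr R_{jk}$ decay exponentially in $|\operatorname{Im}(s_a-s_b)|$. Hence
$$\operatorname{Ad}(\Lambda_0\Pi)\mathscr R_{jk}=O\big((\operatorname{Re}(s_a-s_b))^{p_1}\big).\tag{20}$$
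If $j$ and $k$ lie in the same block, then $\mathscr R_{jk}$ is bounded and commutes with $\Lambda_0\Pi$.

Fix a component of $\mathcal N-\mathcal N^\flat$, and let $r$ be the sum of $\operatorname{Re}u_a$ over those $a$ with $\gamma_a\ne0$. Cut the sequence of blocks at every $a$ with $\gamma_a=0$, obtaining intervals $I$. By (T), our component is a component of $\bigotimes_I\mathcal N_I$. Within each $I$ we have $\operatorname{Re}(s_a-s_b)\le r$. So (20) and Gaussian elimination give $\operatorname{Ad}(\Lambda_0\Pi)\bigotimes_I\mathcal N_I=O(r^{p_2})$ for some $p_2$. The factor (19) is at most $e^{-r}$. We conclude that $\operatorname{Ad}(\Lambda)\mathcal N$ is bounded and equals $\mathcal N^\flat+o(1)$.

**Step 4: conclusion.** By (6), $J^0\Pi^{-1}$ and its inverse are bounded, and $J^0\Pi^{-1}=J^{0\flat}+o(1)$. Formula (13) gives
$$\Xi=N^{-1}G\,e^{\Theta(c;\mu)}J^0\operatorname{Ad}(e^{s\cdot\mu})\mathcal N,\qquad\Phi=N^{-1}G\,e^{\Theta(c;\mu)}(J^0\Pi^{-1})\operatorname{Ad}(\Lambda)\mathcal N.$$
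Both assertions now follow from Steps 1–3. ∎

### 5.2. Arbitrary real part

From now on $c$ has its given value.

**Proposition 6.** *For every $\mu\in\mathfrak A^\circ$, we have $\Phi=X^\flat+o(1)$. For every $\mu\in\mathfrak A$, there is $p_3$ such that*
$$\Xi(s;\mu+t\rho)^{\pm1}=O\Big(t^{-p_3}\prod_a|u_a|^{p_0}\Big)\qquad(s\in Z,\ 0<t\le1).\tag{21}$$

*Proof.* Let $f(s;\mu)$ be one of the three functions $\Phi$ and $\Xi^{\pm1}\prod_au_a^{-p_0}$. It is holomorphic in $\mu\in\mathfrak A^\circ$. Choose $t_1\ge0$ such that Proposition 5 applies to $\mu+t_1\rho$. Let $\mathsf U$ be the transport matrix of (10) from $\mu+t_1\rho$ to $\mu$. Then
$$\Phi(s;\mu)=\mathsf U\,\Phi(s;\mu+t_1\rho)\,e^{t_1s\cdot\rho},$$
and the same formula holds for $\Xi$.

Choose a Hermitian form for which the products of weight spaces are mutually orthogonal. On the edge $\partial_0Z=\{\operatorname{Re}u_a=C\text{ for all }a\}$, the operator $\sum_jz_j\rho^{(j)}$ is skew-Hermitian plus bounded. Gronwall's inequality gives, on this edge,
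$$\|\mathsf U^{\pm1}\|\le\exp\Big(\mathrm{const}\cdot t_1+\int_0^{t_1}\|A(0;\mu+t\rho)\|\,dt\Big).\tag{22}$$
So $f$ is bounded on $\partial_0Z$, locally uniformly in $\mu$.

Form the Poisson integral of $f|_{\partial_0Z}$ for the product of half-planes $Z$. For fixed $s$, it is holomorphic in $\mu\in\mathfrak A^\circ$. When all $\operatorname{Re}\alpha_i(\mu)>t_0$, it equals $f(s;\mu)$, because $f$ is then bounded and holomorphic on $Z$. Since $\mathfrak A^\circ$ is connected, it equals $f(s;\mu)$ for all $\mu\in\mathfrak A^\circ$. Therefore
$$\sup_Z\|f\|\le\sup_{\partial_0Z}\|f\|.\tag{23}$$

In particular, the functions $\mu\mapsto\Phi(s;\mu)$, for $s\in Z$, are locally uniformly bounded on $\mathfrak A^\circ$. Along any sequence with $\min_a\operatorname{Re}u_a\to\infty$, they converge to $X^\flat$ on an open subset. By Vitali's theorem they converge to $X^\flat$ on all of $\mathfrak A^\circ$.

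The bound for $\Xi^{\pm1}$ given by (22), (23) and Proposition 5(a) extends by continuity to $\mathfrak A\cap\mathcal O$. If $\mu\in\mathfrak A$ and $t>0$, then $\mu+t\rho\in\mathfrak A\cap\mathcal O$. Moreover $A(0;\mu+t\rho)=O(1/t)$ as $t\to0$. This gives (21). ∎

## 6. Proof of the theorem

### 6.1. Singular twists

We extend the definition of $X_\sigma$ to all $\mu\in\mathfrak A$. Near $t=0$,
$$A(\mu+t\rho)=-\frac{\hbar\mathsf c}{t}+\text{holomorphic},\qquad\mathsf c=\sum_{\alpha>0,\ e^{\alpha(\mu)}=1}x_\alpha^-x_\alpha^+.$$
Up to terms in $U(\mathfrak h)$ with rational eigenvalues, $2\mathsf c$ is the Casimir element of the centralizer of $e^\mu$. So $\mathsf c$ has rational eigenvalues, and $m+\hbar\operatorname{ad}\mathsf c$ is invertible for all $m\ge1$.

Hence (10) has a unique solution
$$F^0_\sigma(z;t)=\Big(1+\sum_{m\ge1}h_m(z)t^m\Big)t^{-\hbar\mathsf c}.$$
For $t>0$ it is regular in $z$ everywhere. In the recursion for $h_m$, the variable $z$ enters only through the term $\sum_jz_j\rho^{(j)}$ of $A_\sigma$. Therefore
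$$\|h_m(z)\|\le\big(C_1(1+|z|)\big)^m\tag{24}$$
for some $C_1\ge1$. Define
$$X_\sigma(z;\mu)=F^0_\sigma(z;t)^{-1}X_\sigma(z;\mu+t\rho).$$
This is independent of $t>0$. It agrees with (13) when $\mu\in\mathcal O$, and Proposition 4 remains true for it.

Uniqueness of $F^0_\sigma$ gives $R_{\tau\sigma}F^0_\sigma=F^0_\tau R_{\tau\sigma}$. The operator $e^{-\mu^B}$ commutes with $\mathsf c$. So for $\sigma=(B,B')$ and $\tau=(B',B)$, uniqueness and (11) give
$$F^0_\sigma(z-e_B;t)=e^{-(\mu+t\rho)^B}F^0_\tau(z;t)\,e^{\mu^B}.$$
It follows that (14) and (15) hold for all $\mu\in\mathfrak A$.

Finally,
$$\Xi(s;\mu)=F^0(z;t)^{-1}\,\Xi(s;\mu+t\rho)\,e^{ts\cdot\rho}.$$
Take $t=1/(3C_1(1+|z|))$. By (21) and (24), $\Xi(s;\mu)^{\pm1}$ has polynomial growth on $Z$.

### 6.2. Existence and properties (A)–(C)

For an ordering $\sigma$ of the blocks, put
$$\Psi_\sigma(s)=R_{\mathrm{id},\sigma}\,X_\sigma(z;\mu),\qquad z_j=s_a+c_j\quad(j\in B_a).$$
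By (2) and Proposition 4, the restriction of $X_\sigma$ to these $z$ is meromorphic and generically invertible. For orderings of blocks, $R_{\tau\sigma}$ and $\mathscr R_{\tau\sigma}$ only exchange factors from different blocks. They are the corresponding products of the matrices $R_{ab}$ and $\mathscr R_{ab}$ of §1.3.

By (14), $\Psi_\sigma=\Psi_\tau\mathscr R_{\tau\sigma}$. This proves (A).

Fix $a$. Let $\sigma$ and $\tau$ be obtained from the standard ordering by moving $a$ to the first and to the last place respectively. By (15),
$$\Psi_\sigma(s-e_a)=R_{\mathrm{id},\sigma}(s-e_a)\,e^{-\mu^{(a)}}R_{\tau,\mathrm{id}}(s)\,\Psi_\sigma(s).$$
We have $R_{\mathrm{id},\sigma}=R_{a,a-1}\cdots R_{a1}$ and $R_{\tau,\mathrm{id}}=R_{an}\cdots R_{a,a+1}$, so this is the $a$-th equation (3). The functions attached to different orderings differ by periodic right factors. Hence each of them solves all the equations (3).

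On $Z_\sigma$ with $C$ large, $R_{\mathrm{id},\sigma}^{\pm1}$ is holomorphic and bounded, and it tends to $1$. So (B) follows from §6.1. Property (C) follows from Proposition 6, with $\Upsilon_a(\mu)=X_{B_a}(c;\mu)$.

### 6.3. Uniqueness

Let $\Psi'$ be another fundamental solution satisfying (B). Then $S=\Psi_\sigma^{-1}\Psi'$ is periodic and holomorphic on $Z_\sigma$, hence entire. The function $\operatorname{Ad}(e^{s\cdot\mu})S$ has polynomial growth on $Z_\sigma$.

Consider a nonzero Fourier coefficient, of index $m\in\mathbb Z^n$, of the part of $S$ that changes the weights of the $V_a^q$ by $(\beta_1,\dots,\beta_n)$. Integrating over a period shows that
$$\exp\Big(-\sum_a\big(2\pi m_a+\operatorname{Im}\beta_a(\mu)\big)\operatorname{Im}s_a\Big)$$
has polynomial growth in $\operatorname{Im}s\in\mathbb R^n$. Hence $2\pi m_a+\operatorname{Im}\beta_a(\mu)=0$ for all $a$.

If $\mu=0$, then $m=0$, so $S$ is constant.

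Now let $\mu\in\mathfrak A^\circ$ satisfy $\operatorname{Im}\beta(\mu)\notin2\pi\mathbb Z$ for every nonzero difference $\beta$ of two weights of any $V_a$. This excludes finitely many real hyperplanes. Then all $\beta_a$ and $m_a$ vanish. So $S$ is constant and commutes with $\Lambda_\sigma$, and (C) forces $S=1$. This proves (D). ∎
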